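# Dimension of moduli of Brill-Noether pairs in all ranks

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper proves a form of the Brill-Noether dimension theorem, and of the Gieseker-Petri theorem, which holds for bundles of all ranks at once. Let $X$ be a smooth complex projective curve of genus $g\ge2$ with canonical bundle $K$. A Brill-Noether pair (or coherent system) of type $(r,d,l)$ consists of a bundle $E$ of rank $r$ and degree $d$ and a subspace $\Lambda\subset H^0(E)$ of dimension $l$. King and Newstead [14] constructed moduli spaces $G_\alpha(r,d,l)$ of such pairs as a tool for higher rank Brill-Noether theory. At an $\alpha$-stable pair the dimension is at least
$$\beta(r,d,l)=ld-r(l-r)(g-1)-l^2+1,$$
and the space is smooth of this dimension precisely when the Petri map
$$\Lambda\otimes H^0(E^*\otimes K)\to H^0(E\otimes E^*\otimes K)$$
is injective ([2] §3).

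We consider the pairs for which $\Lambda\otimes\mathcal O_X\to E$ is surjective, and both $E$ and the kernel $M$ are stable. These are $\alpha$-stable for every $\alpha>0$ (see 2.1), so they form an open subscheme $S(r,d,l)$ common to all the $G_\alpha(r,d,l)$. Our main result describes it.

**Theorem 1.** *For every $\varepsilon>0$ there is a $g_0$, depending only on $\varepsilon$, with the following property. Let $X$ be a very general curve of genus $g\ge g_0$, and let $(r,d,l)$ be any type with*
$$\varepsilon l\le r\le(1-\varepsilon)l,\qquad ld\ \ge\ (1+\varepsilon)\,r(l-r)(g-1).$$
*Then $S(r,d,l)$ is a non-empty normal local complete intersection, and every component has dimension $\beta(r,d,l)$. The Petri map is injective outside a closed subset of codimension at least two.*

The inequality $\beta\ge0$ forces $ld>r(l-r)(g-1)$, so the bound on the degree is optimal up to the factor $1+\varepsilon$. For example, when $l=2r$ the theorem covers every rank and every slope $d/r\ge(1+\varepsilon)(g-1)/2$. It also describes the Brill-Noether locus near the bundles in question which have exactly $l$ sections, since there the two spaces agree.

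The main step is Theorem 3.1, which is more general. It concerns all maps from $X$ to a Grassmannian along which the tangent bundle has minimal slope at least $(1+\varepsilon)(g-1)$, and it applies to every curve of large hyperbolic systole. Non-emptiness is proved in Section 4.

For $r=1$ the dimension is due to Griffiths and Harris [12] and the smoothness to Gieseker [11]. In higher rank both can fail on a general curve. To find the dimension of each component, and whether it is reduced, are among the basic questions listed in [21] §2. Teixidor i Bigas [23] constructed *one* component of the expected dimension for a wide range of types, and it is shown in [6] to be generically smooth.

Control of *all* components has been available in particular ranges. These include $l=r+1$ [2], slopes at most two [3], rank two with canonical determinant [24], and large degree ([1], [22]). Butler [5] conjectured that the kernel of a general generated pair is again stable in a suitable sense; see [9] for rank one and for slopes above $2g-2$.

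Two of our tools come from other subjects. Lehmann, Riedl and Tanimoto [19] study obstructed curves on a Fano variety through adjoint divisors on the varieties they sweep out, and we use the same principle. In their work the target is fixed and the degree is large. Here the Grassmannian may be arbitrarily large compared with $g$, and the degree is close to the least possible. We also use a Bergman kernel estimate of the kind familiar from limit multiplicity theorems [7].

The theorem falls short of a complete Brill-Noether theory. We do not prove irreducibility, or emptiness when $\beta<0$. We say nothing about non-generated pairs or pairs with very unstable kernel, and the proof gives a very large $g_0$.

## 2. Notation and Preliminary Results

Throughout, $\gamma=g-1$. We write $\mu_{\min}$ and $\mu_{\max}$ for the extreme Harder-Narasimhan slopes of a bundle, and use freely that they are additive under tensor products. For a type $(r,d,l)$ with $0<r<l$, put
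$$s=l-r,\qquad m=\min(r,s),\qquad N=rs,\qquad \chi=ld-N\gamma .$$
Thus $\beta=\chi-l^2+1$.

**2.1.** Let $V$ be a vector space of dimension $l$, let $\mathrm{Gr}$ be the Grassmannian of its $r$-dimensional quotients, and let $\mathrm{Mor}$ be the scheme of maps $X\to\mathrm{Gr}$ of degree $d$. A point $x\in\mathrm{Mor}$ is an exact sequence of bundles
$$0\to M\to V\otimes\mathcal O_X\to E\to0 .$$
The pulled back tangent bundle $T=\mathcal Hom(M,E)$ has rank $N$, degree $ld$ and Euler characteristic $\chi$. Near $x$, the scheme $\mathrm{Mor}$ is cut out by $h^1(T)$ equations in a smooth variety of dimension $h^0(T)$ ([16] I.2, II.1). The kernel of the Petri map is $H^0(M\otimes E^*\otimes K)=H^1(T)^*$.

Suppose that $E$ and $M$ are stable and $d>0$. Then $H^0(M)=0$, so $V\subset H^0(E)$. If a non-zero subspace $\Pi\subset V$ generates $F\subset E$, then the kernel of $\Pi\otimes\mathcal O_X\to F$ lies in $M$, so
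$$(\dim\Pi-\operatorname{rk}F)\,\frac ds\le\deg F\le\operatorname{rk}F\cdot\frac dr .$$
Hence $\dim\Pi/\operatorname{rk}F\le l/r$, and the pair is $\alpha$-stable for all $\alpha>0$ (cf. [4]). These points form an open subscheme of $\mathrm{Mor}$. Forgetting the identification of $\Lambda$ with $V$ makes it a principal $PGL(V)$-bundle over $S(r,d,l)$.

**2.2.** Only one invariant of the curve enters Section 3.

**Definition 2.2.** A bundle is *low* if it is zero or has $\mu_{\max}\le\gamma$. We write $\varphi=\varphi(X)$ for the supremum of $h^0(F)/\operatorname{rk}F$ over non-zero low bundles. For any bundle $F$, we write $F_+$ for the part of its Harder-Narasimhan filtration with slopes greater than $\gamma$.

Note that $\varphi\ge1$. Both $F/F_+$ and $F_+^*\otimes K$ are low, so
$$h^0(F)\le\chi(F_+)+\varphi\operatorname{rk}F. \tag{1}$$
We need $\varphi$ to be a small fraction of $\gamma$. The bound of about $g/4$ in [8] is not enough for this.

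**Lemma 2.2.** *For a very general curve of genus $g$, the ratio $\varphi/\gamma$ tends to zero as $g\to\infty$.*

**Proof.** Give $X$ its hyperbolic metric, of area $4\pi\gamma$, and let $\varrho$ be its injectivity radius. It suffices to consider stable bundles $F$ of slope $\mu\le\gamma$. By [20], $F$ has a Hermitian metric of constant central curvature. On the unit disc, centred at a lift of any $p\in X$, a section is therefore a holomorphic vector-valued function $f$ with squared length $(1-|z|^2)^{\mu/\gamma}|f|^2$. Since $|f|^2$ is subharmonic, the squared $L^2$ norm of the section is at least
$$|f(0)|^2\int_{|z|<\tanh(\varrho/2)}\frac{4\,dx\,dy}{1-|z|^2}=8\pi\log\cosh(\varrho/2)\,|f(0)|^2 .$$
So the squared lengths at $p$ of an orthonormal basis of $H^0(F)$ add up to at most $\operatorname{rk}F/(8\pi\log\cosh(\varrho/2))$. Integration over $X$ gives
$$\varphi(X)\le\frac{\gamma}{2\log\cosh(\varrho/2)} .$$
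In every large genus there is a surface with $\varrho\ge c\log g$, for an absolute constant $c>0$ [13]. Finally, the curves carrying a semistable bundle of given rank and degree with at least a given number of sections form a Zariski closed subset of moduli. A bound for one curve thus holds for the very general curve. ∎

**2.3.** Fix $0<\varepsilon\le\frac12$ and put $\sigma=\varepsilon\gamma$. Let $U\subset\mathrm{Mor}$ be the open subscheme on which $\mu_{\min}(T)\ge\gamma+\sigma$. At a point of $U$, every subsheaf $F\subset T$ satisfies
$$\chi(F)\le\chi-\sigma(N-\operatorname{rk}F),\qquad h^0(F)\le\chi-\sigma(N-\operatorname{rk}F)+\varphi N. \tag{2}$$
The second inequality follows from (1) and the first, applied to $F_+$.

When the rank is large, small pieces of $E$ and $M$ cannot be detected by estimates such as (2). The next definition is used to remove them.

**Definition 2.3.** A *frame* at $x$ is a pair of subbundles $M_0\subset M\subset M_1$ of $V\otimes\mathcal O_X$ such that $M_0^*$ and $(V\otimes\mathcal O_X)/M_1$ are low. If these have ranks $c_0$ and $c_1$, the *size* of the frame is $c=c_0+c_1$. We put
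$$\mathcal V=M_1/M_0,\qquad M'=M/M_0,\qquad E'=M_1/M,\qquad T'=\mathcal Hom(M',E')\subset T .$$

**Lemma 2.3.**

i) *The frames of size $c$, at all points of $\mathrm{Mor}$ together, lie in a bounded family of dimension at most $c(l\varphi+c\gamma)$.*

ii) *Every subsheaf of $\mathcal End\,\mathcal V$ has degree at most $\gamma cl$.*

iii) *If $x\in U$, every subsheaf $F$ of $T'^*\otimes K$ has $\chi(F)\le-\sigma\operatorname{rk}F+\gamma cl$.*

**Proof of (i).** A low quotient $Q$ of $V\otimes\mathcal O_X$ of rank $c_1$ has degree between $0$ and $\gamma c_1$. The tangent space to the Quot scheme at $Q$ has dimension at most
$$l\,h^0(Q)-\chi(\mathcal End\,Q)\le c_1(l\varphi+c_1\gamma).$$
The same applies to the quotient $M_0^*$ of $V^*\otimes\mathcal O_X$. ∎

**Proof of (ii).** The bundle $\mathcal End\,\mathcal V$ has degree $0$. It is a quotient of the subbundle $\mathcal Hom((V\otimes\mathcal O_X)/M_0,M_1)$ of $\operatorname{End}V\otimes\mathcal O_X$, which has degree at least $-\gamma cl$. So the kernel has degree at least $-\gamma cl$, while the inverse image of any subsheaf has degree at most $0$. ∎

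**Proof of (iii).** Let $\mu=\mu_{\min}(E)$ and $\nu=\mu_{\min}(M^*)$. These are non-negative, and $\mu+\nu\ge\gamma+\sigma$. A quotient of $E'$, extended by $E/E'$, is a quotient of $E$. Hence the Harder-Narasimhan factors of $E'$, of ranks $r_i$ and slopes $\mu_i$, satisfy
$$\sum r_i\max(\mu-\mu_i,0)\le\gamma c_1 .$$
The factors of $M'^*$ satisfy the corresponding inequality with $\nu$ and $c_0$. Filtering $T'$ by tensor products of these factors, we find that each quotient $Q$ of $T'$ has $\deg Q\ge(\gamma+\sigma)\operatorname{rk}Q-\gamma cl$. Now dualise. ∎

**2.4.** We need one fact about spaces of matrices.

**Lemma 2.4.** *Let $W$ be a space of $r'\times s'$ matrices of codimension at least $q(r'+s')$, where $1\le q\le\min(r',s')$. After a change of bases, no non-zero element of $W$ is supported in the top left $q\times q$ block.*

**Proof.** The subspaces of given dimension for which the conclusion fails form a closed set in a Grassmannian, stable under $GL(r')\times GL(s')$. If this set is non-empty, it contains a point fixed by a Borel subgroup. Such a subspace is spanned by matrix units forming a Young diagram, which we may take to be anchored at the bottom right corner. Since it meets the top left block, it contains all units in positions $(i,j)$ with $i,j\ge q$. Its codimension is then less than $q(r'+s')$. ∎

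**2.5.** On the Grassmannian of an $l$-dimensional space, the canonical bundle must be twisted $l$ times to acquire a section. The next proposition shows that, given enough additional affine functions, one may save $q-1$ of these twists at a cost of about $q^2$ functions. The product of antidiagonal minors used in the proof is familiar from Frobenius splitting (cf. [15]).

Let $\mathrm{Gr}'$ be the Grassmannian of $r'$-dimensional quotients of a space of dimension $l'=r'+s'$. Let $\bar A$ be the projective completion of a vector space $A$. Let $L_0$ be a smooth projective variety with a morphism to $\mathrm{Gr}'\times\bar A$, and let $H_1$ and $H_2$ be the pull-backs of the two hyperplane classes.

**Proposition 2.5.** *Suppose that the morphism is an immersion at $y\in L_0$ and takes $y$ into $\mathrm{Gr}'\times A$. Let $a$ and $u$ be the two components of its differential at $y$, and let $v=\dim\ker a$. Suppose that $a(\ker u)$ has codimension at least $ql'$ in the tangent space of $\mathrm{Gr}'$, where $1\le q\le\min(r',s')$. If*
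$$D=n_1H_1+n_2H_2,\qquad n_1\ge l'-q+1,\quad n_2\ge q^2+v+1,$$
*then $K_{L_0}+D$ has a section which does not vanish at $y$.*

**Proof.** Use matrix coordinates $(a_{ij})$ on a big cell centred at the image of $y$, with bases given by Lemma 2.4 for $W=a(\ker u)$. In suitable trivialisations, all minors of $(a_{ij})$ are sections of $H_1$ and all affine functions on $A$ are sections of $H_2$. For a large integer $B$, put
$$w_{ij}=B^2+B(i+j)+ij .$$
These weights increase strictly with $i+j$, and the largest is less than twice the smallest.

Go through the positions with $i+j>q$ in order of non-increasing weight. Retain $a_{ij}$ whenever its differential on $T_yL_0$ is independent of those already retained. On the common kernel of the retained differentials, $a$ is supported in the top left block. This kernel thus has dimension $t\le q^2+v$, and $u$ is injective on it. We can therefore add $t$ affine functions $u_1,\dots,u_t$ vanishing at $y$ to obtain local coordinates $z_1,\dots,z_n$ on $L_0$.

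Give each retained $a_{ij}$ the weight $w_{ij}$, and each $u_i$ the largest of the weights. Then every $a_{ij}$, retained or not, has weighted order at least $w_{ij}$. Indeed, its linear part involves only coordinates of at least that weight, and its other terms have larger weight.

For $q<b\le l'$, let $f_b$ be the minor on the rows and columns of the retained entries with $i+j=b$, or $1$ if there are none. By the rearrangement inequality, its antidiagonal term has strictly smaller weighted order than all its other terms. So
$$f=\prod_b f_b\prod_i u_i$$
is a section of $(l'-q)H_1+tH_2$ with initial form $\pm z_1\cdots z_n$. By semicontinuity ([18] §9.5), the log canonical threshold of $f$ at $y$ is $1$.

Let $\mathfrak b$ be the base ideal of the sections of $H_1+H_2$ vanishing at $y$. Near $y$ it is the maximal ideal. Consider the multiplier ideal $\mathcal J=\mathcal J(f^{1-\theta}\cdot\mathfrak b^{1/2})$ for a small rational $\theta>0$. It is trivial on a punctured neighbourhood of $y$. It is non-trivial at $y$, because the weighted order of $f$ equals the log discrepancy of the weighted valuation, while that of $\mathfrak b$ is positive.

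The class $D-(1-\theta)\operatorname{div}f-\frac12(H_1+H_2)$ is nef and big. Nadel vanishing ([18] §9.4) therefore gives $H^1(\mathcal O(K_{L_0}+D)\otimes\mathcal J)=0$. As $y$ is isolated in the zero scheme of $\mathcal J$, the required section exists. ∎

**2.6.** Such sections lead to inequalities through Fujita's theorem [10]. This states that, if $\pi:L\to X$ is a surjective morphism with connected fibres from a smooth projective variety, then every quotient of $\pi_*\omega_{L/X}$ has non-negative degree.

**Lemma 2.6.** *Let $\Gamma\subset L$ be a section of $\pi$ with normal bundle $\mathcal N\ne0$, and let $D$ be a big semiample divisor on $L$. Suppose that, for general $p$, the divisor $K_{L_p}+D$ has a section not vanishing at $\Gamma\cap L_p$. Then $\deg\mathcal N\le D\cdot\Gamma$.*

**Proof.** Apply Fujita's theorem to the cyclic cover branched along a smooth member of a large multiple of $D$. The direct summand $\pi_*\omega_{L/X}(D)$ then has no quotient of negative degree. By hypothesis it maps non-trivially to the line bundle $\omega_{L/X}(D)|_\Gamma$, whose degree is $D\cdot\Gamma-\deg\mathcal N$. ∎

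## 3. Dimension of the Obstructed Locus

We suppose that the Petri map has a kernel along a family of nearly the expected dimension, and derive a contradiction. After a small frame is removed, all elements of the kernel have large rank (3.2). On a large subfamily, the value of such an element at a point is nearly determined by the value of the map to the Grassmannian (3.3). This produces a variety which closely resembles the Grassmannian but carries many affine functions (3.4). We rule this out for large $l$ in 3.5, and for bounded $l$ in 3.6.

**3.1.** Let $Z\subset U$ be the closed subset on which $H^1(T)\ne0$.

**Theorem 3.1.** *There is a $\delta>0$, depending only on $\varepsilon$, such that the following holds. If $\varphi(X)\le\delta\gamma$ and $m\ge\varepsilon l$, then*
$$\dim Z\le\chi-\delta\gamma l .$$

Note that $\delta\gamma\ge\varphi\ge1$, so $\delta\gamma l\ge2$. Every component of $U$ has dimension at least $\chi$, and $U\setminus Z$ is smooth of dimension $\chi$. The local description in 2.1 and Serre's criterion therefore give the following.

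**Corollary 3.1.** *Under the same hypotheses, $U$ is empty or is a normal local complete intersection of pure dimension $\chi$.*

For the rest of this section, suppose that $Y\subset Z$ is irreducible with $\dim Y>\chi-\delta\gamma l$. We take $\delta$ sufficiently small in terms of $\varepsilon$. All constants implied by $O(\ )$ depend only on $\varepsilon$.

**3.2.** We first choose a frame.

**Lemma 3.2.** *There are an irreducible locally closed subset $Y_1\subset Y$ and a frame common to all its points, of size $c\le8\delta l/\varepsilon^2$, such that*

i) *$\dim Y_1\ge\chi-O(\delta)\gamma l^2$;*

ii) *at each point of $Y_1$ there is a non-zero map $\eta:E'\to M'\otimes K$, and every such map has rank at least $\varepsilon^2l/16$.*

**Proof.** Put $b=\varepsilon m/8$. The points of $Y$ which admit a frame of a given size form a constructible set. Let $c\le b$ be the largest size for which this set is dense; size $0$ always qualifies. Shrink $Y$ so that no point has a frame of size in $(c,b]$.

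For $\delta\le\varepsilon^2/8$ we have $l\varphi\le\delta\gamma l\le\sigma m/8$, and also $c\gamma\le\sigma m/8$. By Lemma 2.3(i), some frame of size $c$ is common to the points of an irreducible $Y_1$ with
$$\dim Y_1>\chi-\delta\gamma l-\sigma cm/4 .$$
The tangent spaces of $Y_1$ lie in $H^0(T')$, and
$$N-\operatorname{rk}T'=c_1s+c_0r-c_0c_1\ge cm/2 .$$
The second inequality in (2) now gives
$$\sigma cm/4\le\delta\gamma l+\varphi N\le2\delta\gamma l^2 .$$
This proves (i) and the bound on $c$. In particular $c\le b/2$.

If $c\ge1$, the first inequality in (2) gives $h^0(T')\ge\dim Y_1>\chi(T')$, so $H^1(T')\ne0$. If $c=0$, this holds because $Y\subset Z$. By Serre duality a non-zero $\eta$ exists.

Let $I$ be the image of any non-zero $\eta$, and $\rho$ its rank. If $I/I_+\ne0$, replace $M_1$ by the kernel of $M_1\to I/I_+$. Otherwise, the saturation of $I\otimes K^{-1}$ in $M'$ has minimal slope greater than $-\gamma$, and we replace $M_0$ by its inverse image in $M$. An extension of low bundles is low, so in either case we obtain a frame with size in $(c,c+\rho]$. Hence $\rho>b-c\ge b/2\ge\varepsilon^2l/16$. ∎

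Shrinking $Y_1$, we may assume that it is smooth and that a non-zero $\eta=\eta_x$ has been chosen algebraically in $x\in Y_1$. The bundle $\mathcal V$ does not depend on $x$.

**3.3.** Let $\mathcal G\to X$ be the Grassmann bundle of $\mathcal V$ of which the points of $Y_1$ are sections. Let $\widetilde{\mathcal G}\to\mathcal G$ be the total space of the relative cotangent bundle twisted by $K$. Each $(x,\eta_x)$ is a section of $\widetilde{\mathcal G}\to X$, with normal bundle an extension
$$0\to T'^*\otimes K\to\mathcal X\to T'\to0 .$$
The tangent space to $Y_1$ at $x$ embeds in $H^0(\mathcal X)$.

**Lemma 3.3.** *There is a smooth irreducible $Y_2\subset Y_1$ with $\dim Y_2\ge\chi-O(\sqrt\delta)\gamma l^2$ whose values in $\widetilde{\mathcal G}_p$, for general $p\in X$, form a set of dimension at most $N+O(\sqrt\delta)l^2$.*

**Proof.** Let $n'$ be the rank of the image of $\mathcal X_+$ in $T'$, and $n''$ the rank of the kernel. By (1), (2) and Lemma 2.3(iii),
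$$\dim Y_1\le\chi(\mathcal X_+)+2N\varphi\le\chi-\sigma(N-n'+n'')+\gamma cl+2N\varphi .$$
So $n''=O(\delta)l^2$, and $\operatorname{rk}\mathcal X_+\le N+O(\delta)l^2$.

Put $j=\lceil\sqrt\delta\,\gamma\rceil$, which is at most $2\sqrt\delta\,\gamma$. The space $H^0(\mathcal X/\mathcal X_+)$ has dimension at most $2N\varphi$. Vanishing at successive general points imposes non-increasing numbers of conditions on it, so the $(j+1)$-st point imposes at most $2N\varphi/j$. Hence the sections of $\mathcal X$ vanishing at $j$ general points span, at one further general point, a space of dimension at most
$$\operatorname{rk}\mathcal X_++2N\varphi/j\le N+O(\sqrt\delta)l^2 .$$

Now take $(x,p_1,\dots,p_j)$ general in $Y_1\times X^j$. Let $Y_2$ be a neighbourhood of $x$ in the fibre of the evaluation map $Y_1\to\prod\widetilde{\mathcal G}_{p_i}$. It has codimension at most $2Nj$. The differentials of evaluation at $j$ and at $j+1$ points have their generic ranks near $x$, so the bound above applies to the evaluation of $Y_2$ at a general $p$. ∎

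**3.4.** Put $\mathcal B=(\mathcal End\,\mathcal V)_+$ and $\mathcal A=(\mathcal End\,\mathcal V/\mathcal B)\otimes K$. Then $\mu_{\max}(\mathcal A)\le3\gamma$, and $\operatorname{rk}\mathcal B\le cl$ by Lemma 2.3(ii). Let $\bar{\mathcal A}\to X$ be the projective completion of the total space of $\mathcal A$, with hyperplane at infinity $H_\infty$. Let $H_2$ be the sum of $H_\infty$ and $4\gamma$ fibres. It is ample, because the corresponding twist of $\mathcal O_X\oplus\mathcal A^*$ has positive minimal slope. Let $H_1$ be the Plücker class of $\mathrm{Gr}$.

The composite
$$\mathcal V\to E'\xrightarrow{\ \eta\ }M'\otimes K\to\mathcal V\otimes K$$
determines a section of $\mathcal A$. We thus obtain a morphism
$$Y_2\times X\to\mathcal G\times_X\bar{\mathcal A}\subset\mathrm{Gr}\times\bar{\mathcal A}.$$
Let $L$ be a projective resolution of the closure of its image, with projection $\pi:L\to X$. We use the same names for divisor classes pulled back to $L$. The rational map from $Y_2\times X$ to $L$ is defined outside codimension two, so it is a morphism once $Y_2$ is shrunk.

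A general $x\in Y_2$ now gives a section $\Gamma$ of $\pi$. In particular, $\pi$ has connected fibres. The curve $\Gamma$ is disjoint from $H_\infty$, so
$$H_1\cdot\Gamma=d,\qquad H_2\cdot\Gamma=4\gamma .$$
Its normal bundle $\mathcal N$ is generically generated by the tangent space $T_xY_2$. There is a generically injective map $(a,u):\mathcal N\to T'\oplus\mathcal A$.

**Lemma 3.4.**

i) *The rank of $\mathcal N$ is at most $N+O(\sqrt\delta)l^2$, and the rank of $a$ is at least $N-O(\sqrt\delta)l^2$.*

ii) *$\deg\mathcal N\ge ld-O(\sqrt\delta)\gamma l^2$.*

iii) *At a general point $p$, the space $a(\ker u)$ has codimension at least $\varepsilon^3l^2/64$ in $T'_p$.*

**Proof of (i) and (ii).** The bound on $\operatorname{rk}\mathcal N$ comes from Lemma 3.3. The subspace of $T_xY_2$ lying in $H^0(\mathcal N_+)$ has codimension at most $\varphi\operatorname{rk}\mathcal N$, and it injects into $H^0(T)$. So
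$$h^0(a(\mathcal N_+))\ge\chi-O(\sqrt\delta)\gamma l^2 ,$$
and (2) gives $\operatorname{rk}a(\mathcal N_+)\ge N-O(\sqrt\delta)l^2$. By (1) we also have $\chi(\mathcal N_+)\ge\chi-O(\sqrt\delta)\gamma l^2$. The bundle $\mathcal N/\mathcal N_+$ is generically generated and so has non-negative degree. Therefore
$$\deg\mathcal N\ge\chi(\mathcal N_+)+\gamma\operatorname{rk}\mathcal N_+\ge ld-O(\sqrt\delta)\gamma l^2 . \qquad ∎$$

**Proof of (iii).** Each vector $\xi\in\mathcal N_p$ comes from a tangent vector to $Y_2$. Let $\dot\eta\in(\mathcal End\,\mathcal V\otimes K)_p$ be the corresponding derivative of $\eta$. The map $\eta$ takes its values in the moving subspace $M'\otimes K$. Differentiating this condition shows that the projection of $\dot\eta$ to $E'\otimes K$ is $a(\xi)\circ\eta$.

If $u(\xi)=0$, then $\dot\eta\in(\mathcal B\otimes K)_p$. So $a(\xi)\circ\eta$ lies in a fixed space of dimension at most $cl$. On the other hand, composition with $\eta$ is a linear map on $T'_p$ of rank
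$$\operatorname{rk}E'\cdot\operatorname{rk}\eta\ \ge\ (\varepsilon l/2)(\varepsilon^2l/16).$$
The codimension is thus at least $\varepsilon^3l^2/32-cl$. ∎

**3.5.** We can now reach a contradiction when $l\ge128/\varepsilon^3$. Put $q=\lfloor\varepsilon^3l/64\rfloor$. Then $q\ge2$ and $q\ge\varepsilon^3l/128$, while $q$ is smaller than the ranks of $E'$ and $M'$. The generic rank $v$ of $\ker a$ is $O(\sqrt\delta)l^2$ by Lemma 3.4(i).

By Lemma 3.4(iii), Proposition 2.5 applies to the general fibre $L_p$, at its point on $\Gamma$, with
$$D=(l-q+1)H_1+(q^2+v+1)H_2 .$$
This divisor is big and semiample on $L$. Lemma 2.6 and Lemma 3.4(ii) give
$$ld-O(\sqrt\delta)\gamma l^2\ \le\ (l-q+1)d+4\gamma(q^2+v+1),$$
and hence
$$\tfrac12qd\le8\gamma q^2+O(\sqrt\delta)\gamma l^2 .$$
Since $ld\ge N\gamma$ and $N\ge\varepsilon l^2/2$, the left side is at least $\varepsilon\gamma lq/4$. The first term on the right is at most $\varepsilon\gamma lq/8$. So $\varepsilon q/8\le O(\sqrt\delta)\,l$, which contradicts the lower bound on $q$ when $\delta$ is small.

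**3.6.** Suppose finally that $l<128/\varepsilon^3$. For small $\delta$, the error terms in the size of the frame and in Lemma 3.4(i) are less than one. Thus $c=0$, $\mathcal A=\operatorname{End}V\otimes K$, and $a:\mathcal N\to T$ is generically an isomorphism.

The map $L\to\mathrm{Gr}\times X$ is then generically finite. Its ramification divisor $R$ does not contain $\Gamma$, and by Lemma 3.4(ii)
$$e:=R\cdot\Gamma=ld-\deg\mathcal N=O(\sqrt\delta)\gamma .$$
As $\mathcal N$ has colength $e$ in $T$, we have $\mu_{\min}(\mathcal N)\ge\gamma+\sigma-e$.

The vector fields given by $\mathfrak{sl}(V)$ lift to $L$ with poles bounded by $R$, and they are tangent to the fibres of $\pi$. The matrix entries of the map $L\to\bar{\mathcal A}$ are sections of $\pi^*K(H_\infty)$. Differentiating them at most $j$ times along these vector fields gives a finite-dimensional space of sections of
$$\mathcal L_j=\pi^*K\big((j+1)H_\infty+2jR\big).$$
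Let $F_j\subset\pi_*\mathcal L_j$ be the subsheaf that they generate. Then $\deg F_j\ge0$.

Filter $F_j$ by order of vanishing along $\Gamma$. The $i$-th factor is a subsheaf of $\operatorname{Sym}^i\mathcal N^*\otimes\mathcal L_j|_\Gamma$, so its slope is at most
$$2\gamma+2je-i(\gamma+\sigma-e).$$
Put $j_0=\lceil(N+1)(1+3/\varepsilon)\rceil$, which is bounded in terms of $\varepsilon$. For $j\le j_0+1$ and small $\delta$, this slope is at most $3\gamma$ when $i\le1$, and at most $-\sigma$ when $i\ge2$. The factors with $i\le1$ have total rank at most $N+1$. Hence $\operatorname{rk}F_j\le j_0$.

It follows that $\operatorname{rk}F_j=\operatorname{rk}F_{j+1}$ for some $j$. So on a general fibre $L_p$ the matrix entries lie in a finite-dimensional $\mathfrak{sl}(V)$-module of rational functions. Evaluation at a general point is a vector in the dual module which is annihilated by a parabolic subalgebra. It is thus a highest weight vector of weight zero, and is annihilated by all of $\mathfrak{sl}(V)$.

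The matrix entries are therefore constant on $L_p$. This says that $u=0$, so $a(\ker u)=T_p$, contrary to Lemma 3.4(iii). The proof of Theorem 3.1 is complete. ∎

## 4. Construction of Stable Pairs

It remains to show that $S(r,d,l)$ is non-empty. As in [23], we work on a reducible curve. One component is used to make both $E$ and $M$ stable.

**4.1.** For a bundle $F$, let $\kappa(F)$ be the maximum of $\mu(F_1)-\mu(F/F_1)$ over proper non-zero subbundles $F_1$, with $\kappa=-\infty$ in rank one. Then $F$ is stable exactly when $\kappa(F)<0$, and always $\kappa\le\mu_{\max}-\mu_{\min}$. A general bundle on a curve of genus $h\ge2$ has $\kappa\le1-h$ [17]. So does a balanced bundle when $h=0$.

Suppose that a bundle $F$ of rank $n$ is given on a smoothing of a nodal curve with smooth components $C$. Then
$$\kappa(F\text{ on the general fibre})\le\sum_C\kappa(F|_C). \tag{3}$$
To see this, take the flat limit of a subbundle of rank $n_1$, after base change. It determines subbundles $F_C\subset F|_C$ of rank $n_1$, and each node imposes at least $n_1$ gluing conditions on $\bigoplus F_C$. Its degree is therefore at most $\sum\deg F_C$. Finally,
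$$\deg F_C\le n_1\mu(F|_C)+\kappa(F|_C)\,n_1(n-n_1)/n .$$

**Lemma 4.1.** *Let $C$ be a smooth curve of genus $h\ne1$, let $\Delta$ be an effective divisor of degree $j\ge1$, and let $e\ge l(2h+j)$. Then there is a map $C\to\mathrm{Gr}$ of degree $e$ with $H^1(T(-\Delta))=0$ and with $\kappa(E),\kappa(M)\le1-h$.*

**Proof.** By duality we may assume $r\le s$. Write $s=s_1+\dots+s_r$ with all $s_i\ge1$. Let $F_i$ be a sum of $s_i$ line bundles of degree at least $2h+j$, chosen so that $\sum\deg F_i=e$. Then $s_i+1$ general sections generate $F_i$, with kernel $\det F_i^*$. Dualising and adding gives a map with $M^*=\bigoplus F_i$ and $E=\bigoplus\det F_i$.

As $T$ is a quotient of $V^*\otimes E$, we have $H^1(T(-\Delta))=0$. Also $H^1(E)=H^1(M^*)=0$, so $H^0(T)$ surjects onto each of $\operatorname{Ext}^1(E,E)$ and $\operatorname{Ext}^1(M,M)$. In a general deformation of the map, both $E$ and $M$ are therefore general. ∎

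**4.2.** We now assemble the pieces.

**Proposition 4.2.** *If $g$ is large in terms of $\varepsilon$ and $(r,d,l)$ is as in Theorem 1, then $S(r,d,l)$ is non-empty on the general curve of genus $g$.*

**Proof.** Take an integer $t$ large in terms of $\varepsilon$, and $g$ large in terms of $t$. Put $h=\lfloor g/(t+\sqrt t)\rfloor$ and $h_0=g-th$, so that
$$h\sqrt t\le h_0\le g/\sqrt t+t .$$
Form a nodal curve of genus $g$ as follows. To a rational curve $P$ attach a curve $C_0$ of genus $h_0$ and $t$ rational curves $P_i$. To each $P_i$ attach a curve $C_i$ of genus $h$, at a point $p_i\in C_i$ which is not a Weierstrass point. Choose a smoothing with regular total space.

For $1\le i\le t$, let $I_i\subset\mathbb Z/l$ consist of the residues of $(i-1)s+1,\dots,is$. Each residue lies in $b$ or $b+1$ of these sets, where $b=\lfloor ts/l\rfloor\ge\varepsilon t/2$. So we can choose integers $n_{ij}$, zero for $j\notin I_i$, such that
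$$h\le n_{ij}\le h+h/b+1\quad(j\in I_i),\qquad\sum_in_{ij}=(b+1)h\quad\text{for all }j .$$
On the total space, put
$$\mathcal L_j=\mathcal O\Big(\sum_in_{ij}(2C_i+P_i)\Big).$$
This line bundle restricts to $\mathcal O(-n_{ij}p_i)$ on $C_i$ and to $\mathcal O((b+1)h)$ on $P$. It is trivial on $P_i$, on $C_0$ and on the general fibre. Define a subbundle $M\subset\bigoplus_j\mathcal L_j$ on the special fibre, with quotient $E$, in the following way.

- On $C_i$, take the sum of the $\mathcal L_j$ with $j\in I_i$. Then $E$ is trivial and $T$ is a sum of bundles $\mathcal O(n_{ij}p_i)$ with $n_{ij}\ge h$. So $H^1(T)=0$.
- On $P$, use Lemma 4.1, with $\Delta$ the $t+1$ nodes and degree $l(t+1)$, and twist by $\mathcal O((b+1)h)$.
- On $C_0$, use Lemma 4.1 with any degree $e\ge l(2h_0+1)$. Move the map by $GL(V)$ to match at the node.
- On $P_i$, join the two prescribed subspaces by a map for which $E$ and $M^*$ are sums of copies of $\mathcal O$ and $\mathcal O(1)$. For this, keep their intersection fixed and move complementary basis vectors along lines.

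On $P_i$ we have $H^1(T(-1))=0$. Working inwards from the ends of the tree, we find that $H^1(T)=0$ on the whole curve. The sequence therefore deforms to a map from a smooth fibre to $\mathrm{Gr}$, and then to a map from the general curve.

Since $r(b+1)h\le Ng/l+lh$, varying $e$ gives every degree
$$d\ge Ng/l+l(h+2h_0+2t+2).$$
The hypothesis gives $d\ge Ng/l-l+\varepsilon^2l\gamma/2$, which suffices by the choice of $t$ and $g$. By (3), both $\kappa(E)$ and $\kappa(M)$ on the general fibre are at most
$$t(h/b+1)+t+1+(1-h_0)\le2h/\varepsilon+2t+2-h\sqrt t<0 .$$
So $E$ and $M$ are stable. ∎

**4.3.** We conclude with the proof of Theorem 1. We may assume $\varepsilon\le\frac12$. Take $\delta$ from Theorem 3.1. By Lemma 2.2 and Proposition 4.2, there is a $g_0$ such that a very general curve of genus $g\ge g_0$ has $\varphi\le\delta\gamma$, and has $S(r,d,l)\ne\emptyset$ for all the countably many types in the theorem.

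If $E$ and $M$ are stable, then $T$ is semistable of slope $ld/N\ge(1+\varepsilon)\gamma$. So the principal $PGL(V)$-bundle over $S(r,d,l)$ described in 2.1 is open in $U$. By Corollary 3.1, $S(r,d,l)$ is a normal local complete intersection of pure dimension $\chi-l^2+1=\beta(r,d,l)$. By Theorem 3.1, the Petri map is injective outside a closed subset of codimension at least $\delta(g-1)l\ge2$. ∎
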